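\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{claim}{Claim}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\Ga}{\Gamma}
\newcommand{\ga}{\gamma}
\newcommand{\D}{\partial}
\newcommand{\eps}{\epsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\wh}{\widehat}
\newcommand{\td}{\widetilde}
\newcommand{\rel}{\;\mathrm{rel}\;}
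\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\isom}{Isom}
\DeclareMathOperator{\aff}{Aff}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\nil}{Nil}
\DeclareMathOperator{\sol}{Sol}

\begin{document}

\title{Diffeomorphism groups of irreducible 3-orbifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Ga$ be a discrete group acting smoothly, properly and cocompactly on $\R^3$. We show that the centralizer of $\Ga$ in $\Diff(\R^3)$ is contractible. We also prove the Generalized Smale Conjecture for all spherical $3$-orbifolds. Neither result assumes orientability. As an application, we compute the homotopy type of the diffeomorphism group of every closed non-orientable prime $3$-manifold that is not aspherical.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Suppose that a discrete group $\Ga$ acts smoothly, effectively and properly on a manifold $X$. We write $\Diff^\Ga(X)$ for the group of diffeomorphisms that commute with $\Ga$, with the $C^\infty$-topology. If $X$ is simply connected, then the diffeomorphism group $\Diff(\cO)$ of the orbifold $\cO=X/\Ga$ is the normalizer of $\Ga$ in $\Diff(X)$, divided by $\Ga$.

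Our main results are the following two theorems.

\begin{theorem}\label{thm_main}
If $\Ga$ acts properly and cocompactly on $\R^3$, then $\Diff^\Ga(\R^3)$ is contractible. Equivalently, for $\cO=\R^3/\Ga$ the homomorphism $\pi_0\Diff(\cO)\to\Out(\Ga)$ is injective, and the identity component $\Diff_0(\cO)$ is aspherical, with fundamental group the center of $\Ga$.
\end{theorem}

\begin{theorem}\label{thm_spherical}
If $\Ga\subset O(4)$ is finite and $\cO=S^3/\Ga$, then the inclusion $\isom(\cO)\hookrightarrow\Diff(\cO)$ is a homotopy equivalence.
\end{theorem}

The orbifolds may have mirrors and isolated singular points, and in Theorem~\ref{thm_main} they need not be geometric. For geometric ones we obtain:

\begin{corollary}\label{cor_geometric}
Let $\cO$ be a closed connected $3$-orbifold.
\begin{enumerate}[label=(\arabic*)]
\item If $\cO$ is hyperbolic, then $\isom(\cO)\hookrightarrow\Diff(\cO)$ is a homotopy equivalence.
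\item If $\cO$ is flat or modeled on $\nil$, then the inclusion of the affine group $\aff(\cO)\hookrightarrow\Diff(\cO)$ is a homotopy equivalence.
\item If $\cO$ is modeled on $\nil$ and its linear holonomy acts irreducibly on the abelianization $\R^2$ of $\nil$, then $\aff(\cO)=\isom(\cO)$.
\end{enumerate}
\end{corollary}

For manifolds, the irreducibility in (3) holds in the non-Haken case, so the corollary contains the theorem of Bamler and Kleiner on non-Haken $\nil$-manifolds \cite{BK3}. Their theorem was the last step in the computation of $\Diff(Y)$ for closed \emph{orientable} prime $3$-manifolds $Y$. Non-orientable aspherical manifolds are covered by \cite{Ha1,Iv}. Our third theorem treats the remaining closed prime manifolds.

\begin{theorem}\label{thm_prime}
Let $Y$ be a closed non-orientable prime $3$-manifold with $\pi_2(Y)\neq0$.
\begin{enumerate}[label=(\arabic*)]
\item If $Y$ is $\RP^2\times S^1$ or the twisted $S^2$-bundle over $S^1$, then $\Diff(Y)$ has the homotopy type of $O(2)\times SO(3)\times\Omega SO(3)$.
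\item Otherwise let $P_1,\dots,P_k$ be a maximal family of disjoint, pairwise non-parallel, two-sided projective planes in $Y$. Then $\Diff(Y)$ has the homotopy type of $H\times(\Omega SO(3))^k$ for a discrete group $H$. In particular $\Diff_0(Y)\simeq(\Omega S^3)^k$.
\end{enumerate}
\end{theorem}

To describe $H$, cut $Y$ along the $P_i$ and cone off the $2k$ boundary components. Then $H$ consists of those mapping classes of the resulting orbifold that preserve the pairing of the cone points.

For free actions, Theorems~\ref{thm_main} and~\ref{thm_spherical} summarize the work of many authors, including \cite{Wa,Ha1,Iv,Ha3,Ga2,HKMR,McS,BK1,BK2,BK3}. We use that case and do not reprove it. For non-free actions, the closest results we know concern $\pi_0$. Mecchia and Seppi \cite{MeSe}, building on \cite{CZ}, proved the $\pi_0$-part of Theorem~\ref{thm_spherical} for orientable orbifolds. Kalliongis and McCullough \cite{KM} described the mapping class groups of sufficiently large irreducible manifolds containing two-sided projective planes.

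Theorem~\ref{thm_main} is also an analog of the Birman--Hilden theorem \cite{BH}. If a finite group $G$ acts on a closed aspherical $3$-manifold $M$, it implies that $\pi_k\Diff^G(M)\to\pi_k\Diff(M)$ is injective for $k\geq1$, and also for $k=0$ if $\pi_1(M)$ has trivial center. Lucas \cite{Lu} raised such questions for homeomorphisms, and showed that injectivity on $\pi_0$ often fails in the reducible case. We do not treat reducible orbifolds, and outside Corollary~\ref{cor_geometric} we do not identify the image of $\pi_0\Diff(\cO)$ in $\Out(\Ga)$.

The proof begins with equivariant concordances of surfaces (Section~\ref{sec_concordance}). The case of $\RP^2$, a parametrized version of a theorem of Livesay \cite{Li}, needs a new argument. Section~\ref{sec_splitting} gives an equivariant form of the Hatcher--Ivanov theorem on incompressible surfaces. As in \cite{BBS}, we compare a space of surfaces with a discrete complex, and we contract the latter by the usual innermost surgeries. Section~\ref{sec_hyperbolic} makes the Ricci flow argument of \cite{BK1} equivariant. In Sections~\ref{sec_main} and~\ref{sec_spherical} we drill out the singular graph, as in \cite{CZ,MeSe}, and cut along tori. Refilling with a large cone order then turns each hyperbolic piece into a closed hyperbolic orbifold.

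\section{Preliminaries}

\subsection{Conventions}
The words {\bf equivalence} and {\bf contractible} are meant in the weak sense. This is enough, since the diffeomorphism groups in the theorems are metrizable Fr\'echet manifolds. We use the equivariant isotopy extension theorem, and the contractibility of spaces of equivariant collars, without comment. In particular, restriction maps are fibrations, and corners may be smoothed.

An {\bf aspherical action} $(X,\Ga)$ is a proper cocompact action on a contractible $3$-manifold $X$, possibly with boundary, such that some normal subgroup $\Ga'\subset\Ga$ of finite index acts freely and preserves orientation. We put $M:=X/\Ga'$ and $G:=\Ga/\Ga'$; the manifold $M$ is irreducible by the Poincar\'e conjecture. In the setting of Theorem~\ref{thm_main}, such a $\Ga'$ exists by \cite[Corollary 1.3]{BLP}. Let
\[ \cD(X,\Ga):=\Diff^\Ga(X\rel\D X) \]
be the group of equivariant diffeomorphisms that are the identity near $\D X$. A surface in $M$ is {\bf incompressible} if its components are $\pi_1$-injective and are not spheres.

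\subsection{Known results}
Besides geometrization, we use the following facts.

\begin{enumerate}[label=(\Alph*),leftmargin=2.2em]
\item If $\Lambda$ acts properly and cocompactly on a contractible surface $F$, then $\Diff^\Lambda(F\rel\D F)$ is contractible. For a spherical $2$-orbifold, $\isom\hookrightarrow\Diff$ is an equivalence. Both statements follow by applying the Beltrami equation to invariant conformal structures, as in \cite{EE}. Isomorphisms between cocompact discrete subgroups of $\isom(\HH^2)$ are induced by diffeomorphisms \cite{Mac}.

\item Theorems~\ref{thm_main} and~\ref{thm_spherical} hold for free actions; see \cite{BK2,BK3} and the references there. The group $\Diff(D^3\rel\D)$ is contractible \cite{Ha3}. If $N$ is compact and $\RP^2$-irreducible, with $\D N\ne\emptyset$, then $\Diff(N\rel\D)$ is equivalent to the space of self-homotopy equivalences rel $\D N$ \cite{Ha1,Iv,Ha3}.

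\item Let $T$ be an incompressible subsurface of the boundary of an orientable irreducible $3$-manifold. A connected two-sided incompressible surface $P$, with $\D P\subset T$, that is homotopic rel $\D P$ into $T$ is parallel to a subsurface of $T$ \cite[Lemma 5.3]{Wa}.

\item For actions of finite groups:
\begin{enumerate}[label=(D\arabic*),leftmargin=2.6em]
\item Actions on $S^3$, on $D^3$ and on closed hyperbolic $3$-manifolds are conjugate to isometric ones \cite{DL}. Actions on closed manifolds modeled on $\R^3$, $\HH^2\times\R$ or $\sol$ preserve a geometric structure \cite[Theorem 2.1]{MS}. Smoothly conjugate orthogonal actions on $S^3$ are orthogonally conjugate \cite{dR}.
\item An action on an orientable aspherical Seifert manifold that preserves the fiber subgroup of $\pi_1$ preserves a Seifert fibration with that fiber subgroup \cite[Theorem 2.2]{MS}.
\item If $F\neq S^2,\RP^2$ is a compact surface, then an action on $F\times I$ that preserves $F\times\D I$ is conjugate to a product action \cite[Theorem 8.1]{MS}.
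\item In an orientable irreducible manifold with empty or incompressible toral boundary, not modeled on $\sol$, the JSJ tori may be chosen invariant \cite[\S8]{MS}.
\item The equivariant sphere and loop theorems hold \cite{MY}.
\end{enumerate}
\end{enumerate}

If the boundary components of an aspherical action are planes, then by (A) the group $\cD(X,\Ga)$ is equivalent to the group of all equivariant diffeomorphisms that preserve each of them.

\subsection{Drilling}
Let $\cO$ be a compact $3$-orbifold. Let $Z\subset\cO$ be a neat suborbifold of dimension $0$ or $1$, or a disjoint union of mirrors. To {\bf drill} $Z$ is to remove an open tubular neighborhood of it. The result $N$ has a new boundary face $E$, the unit normal bundle of $Z$. Let $\Diff_Z(N)$ be the group of diffeomorphisms of $N$ that preserve $E$ and whose restriction to $E$ is isotopic to an orthogonal bundle automorphism. The last condition matters only if $\dim Z=1$. In that case it says that meridians go to meridians of the same cone order.

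\begin{lemma}\label{lem_drill}
Let $\cG\subset\Diff(\cO,Z)$ be the subgroup acting on the tubular neighborhood by orthogonal bundle automorphisms. Then the maps $\Diff(\cO,Z)\leftarrow\cG\to\Diff_Z(N)$ are equivalences. Every finite subgroup of $\Diff_Z(N)$ is conjugate, by an element of the identity component, to the restriction of a finite subgroup of $\cG$.
\end{lemma}

\begin{proof}
The first map is an equivalence by the equivariant tubular neighborhood theorem. For the second, it suffices to see that the bundle automorphisms of $E$ are equivalent to the union of the components of $\Diff(E)$ that they meet. This is trivial for a mirror, and follows from (A) if $\dim Z=0$. If $\dim Z=1$, then $E$ is a finite quotient of tori and annuli. By (A) and Bieberbach's theorem, both groups are then equivalent to the affine automorphisms that preserve the meridians.

A finite group acting on $E$ preserves a metric of constant curvature. If $\dim Z=1$, it therefore preserves the fibration by geodesic meridians. So after an isotopy it acts by bundle automorphisms, and it extends radially.
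\end{proof}

By taking lifts, we also apply the lemma to equivariant diffeomorphisms of covers.

\section{Concordances}\label{sec_concordance}

Let a finite group $H$ act on a compact surface $F$. Denote by $\cC^H(F)$ the group of equivariant diffeomorphisms of $F\times I$ that are the identity near $F\times\{0\}\cup\D F\times I$.

\begin{proposition}\label{prop_concordance}
The group $\cC^H(F)$ is contractible. If $H\subset O(3)$, then $\Diff^H(D^3\rel\D)$ is contractible.
\end{proposition}

\begin{proof}
The second statement follows from the first. Indeed, consider the subgroup of $\Diff^H(D^3\rel\D)$ that acts orthogonally on the ball of radius $\frac12$. It is equivalent to the whole group by the tubular neighborhood theorem, because the fixed set of $H$ is a disk. It is equivalent to $\cC^H(S^2)$ by (A).

Now let $Z\subset F$ be the set of fixed points of nontrivial rotations in $H$. Every equivariant concordance preserves $Z\times I$. Its restriction to $Z\times I$, together with its normal derivative, lies in a contractible group. This group is an extension of the concordances of $Z$ by the equivariant gauge transformations that are trivial over $Z\times\{0\}$. Hence we may remove a neighborhood of $Z$ without changing the homotopy type. Next we remove the fixed curves of reflections in the same way, using that concordances of $1$-manifolds form a contractible group by (A). The remaining action is free. So, passing to the quotient, we may assume that $H$ is trivial and $F$ is connected.

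For $F=S^2$ use (B) and the first paragraph. If $F\neq S^2,\RP^2$, then restriction to $F\times\{1\}$ is a fibration $\cC(F)\to\Diff(F\rel\D)$ with fiber $\Diff(F\times I\rel\D)$. By (A) and (B), $\cC(F)$ is equivalent to the analogous space of homotopy equivalences. That space is a path space, so it is contractible. The last case is the next lemma.
\end{proof}

\begin{lemma}\label{lem_rp2}
The group $\cC(\RP^2)$ is contractible.
\end{lemma}

\begin{proof}
Let $\cP$ be the space of surfaces in $\RP^2\times\R$ that are isotopic to a level. The space of collars of $\RP^2\times\{0\}$ in $\RP^2\times[0,\infty)$ is contractible, and it fibers over a copy of $\cP$ with fiber $\cC(\RP^2)$. So it suffices to show that $\cP$ is contractible.

Call the graph $\{(\ell(t),t)\}$ of a smooth map $\ell:\R\to\RP^2$ a {\bf line}. Let $U_\ell\subset\cP$ be the open set of surfaces that meet this line exactly once, and transversally.

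\begin{claim}
Every $P\in\cP$ lies in some $U_\ell$.
\end{claim}

\begin{proof}
Let $V_+$ and $V_-$ be the regions above and below $P$. Let $T_\pm$ be the set of $t$ such that the level $\RP^2\times\{t\}$ contains a one-sided circle lying in $V_\pm$. These sets are open. They are disjoint, because any two one-sided circles in $\RP^2$ meet. Also $t\in T_\pm$ whenever $\pm t$ is large.

Suppose that $t\notin T_+\cup T_-$, and let $C_t$ be the intersection of $P$ with this level. An orientable compact subsurface of $\RP^2$ has non-orientable complement. So every neighborhood of $C_t$ in the level contains a loop that is nontrivial in $\pi_1$. Projecting to $P$, we see that every neighborhood of $C_t$ in $P$ contains a one-sided circle. This can happen for at most one $t$. Hence $T_+=(t_0,\infty)$ and $T_-=(-\infty,t_0)$ for some $t_0$.

For small $\eps>0$, choose one-sided circles $c_\pm\subset\RP^2$ with $c_\pm\times\{t_0\pm\eps\}\subset V_\pm$. Pick $x\in c_+\cap c_-$. Cover $[t_0+\eps,\infty)$ by a locally finite chain of overlapping intervals $J_i$ for which there are one-sided circles $c_i$ with $c_i\times J_i\subset V_+$ and $c_0=c_+$. Consecutive circles meet. So there is a strictly ascending path in $V_+$ from $(x,t_0+\eps)$ to infinity. Similarly, there is a strictly descending path in $V_-$ from $(x,t_0-\eps)$.

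The two points $(x,t_0\pm\eps)$ lie on opposite sides of $P$. Since $P$ is compact, for small $\eps$ they lie in a coordinate box of one of two kinds. Either the coordinates are product coordinates and $P$ is a graph $t=u(x_1,x_2)$, or the coordinates $(x_1,x_2,t)$ preserve levels and $P=\{x_1=0\}$. In both cases the straight segment between the two points ascends and crosses $P$ once, transversally. Smoothing the concatenated path gives $\ell$.
\end{proof}

Next we show that $U:=U_{\ell_1}\cap\dots\cap U_{\ell_n}$ is contractible if the lines are pairwise disjoint and $n\geq1$. It is nonempty, since it contains the levels. After a level-preserving diffeomorphism, the lines are vertical. A compact family in $U$ can be deformed within $U$ to coincide with $\RP^2\times\{0\}$ near the lines. Let $F$ be $\RP^2$ with $n$ small disks removed. We are left with surfaces $F'\subset F\times\R$ such that $F'\cong F$ and $\D F'=\D F\times\{0\}$.

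The projection $F'\to F$ is a homeomorphism on the boundary, so it is onto on $\pi_1$. It is then an isomorphism on $\pi_1$, because finitely generated free groups are Hopfian. By \cite[Theorem 10.2]{He}, the region between a low level and $F'$ is a product. So the surfaces $F'$ are exactly the tops of collars of low levels. They form a contractible space, since we already know that $\cC(F)$ is contractible.

By general position, there is a countable $C^\infty_{\mathrm{loc}}$-dense set of pairwise disjoint lines. By the Claim, the corresponding sets $U_\ell$ cover $\cP$. All their finite intersections are nonempty and contractible, so $\cP$ is contractible by the nerve theorem.
\end{proof}

\section{Splitting along incompressible surfaces}\label{sec_splitting}

Let $(X,\Ga)$ be an aspherical action. Let $S\subset M$ be a $G$-invariant, properly embedded, incompressible surface with a $G$-invariant coorientation. Cutting $X$ along the preimage of $S$ gives pieces $X_j$ with stabilizers $\Ga_j$. These are again aspherical actions.

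\begin{proposition}\label{prop_split}
If every $\cD(X_j,\Ga_j)$ is contractible, then so is $\cD(X,\Ga)$.
\end{proposition}

We may cut along one orbit at a time, so we assume that $G$ is transitive on the components of $S$. Let $F\subset X$ be a component of the preimage of $S$, with stabilizer $A$. Fix an invariant bicollar of $S$, and let $F_t$, $|t|<1$, be the parallel copies of $F$ in it. Define
\[ \cS:=\{f(F_t)\;:\;f\in\cD(X,\Ga),\ |t|<1\}. \]
Each member of $\cS$ is cooriented and $A$-invariant. Its $\Ga$-translates are disjoint and project to a surface in $M$ isotopic to $S$.

The orbit map $\cD(X,\Ga)\to\cD(X,\Ga)\cdot F$ is a fibration, and its base is equivalent to $\cS$. Its fiber fibers over the contractible group $\Diff^A(F\rel\D)$, with fiber equivalent to a product of groups $\cD(X_j,\Ga_j)$. So the proposition follows from:

\begin{lemma}\label{lem_surfaces}
The space $\cS$ is contractible.
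\end{lemma}

\begin{proof}
\emph{Step 1: Collars.} Let $F',F''\in\cS$ be disjoint. We first note that their coorientations point the same way. This is clear if $\D S\neq\emptyset$. Otherwise write $F''=f(F')$. If the coorientations were opposite, then $f$ would move one side of $F'$ into the other. Since $f$ has bounded displacement and fixes $\D X$, that side would be $A$-cocompact and disjoint from $\D X$. Then the closed surface $F'/(A\cap\Ga')$ would bound a compact manifold with the same fundamental group, which is impossible.

By (C), applied in $X/(A\cap\Ga')$, and by (D3), the region between $F'$ and $F''$ is $A$-equivariantly diffeomorphic to $F\times I$. By (A), we may take this product structure to match the bicollar along $\D X$.

Write $F'<F''$ if the following hold: $\Ga F'\cap\Ga F''=\emptyset$, the surface $F''$ lies on the positive side of $F'$, and no other translate of $F'$ or $F''$ meets the closed region $R$ between them. In this case distinct translates of $R$ are disjoint, and we call $R$ a {\bf collar}.

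The set $\cS(R)$ of members of $\cS$ contained in a collar $R$ is contractible. To see this, squeeze $R$ toward its middle, so that we need only consider members that miss $F'\cup F''$. These form the base of a fibration whose total space is a contractible space of equivariant collars of $F'$. The fiber is a concordance group, which is contractible by Proposition~\ref{prop_concordance}.

Let $\cK$ be the simplicial complex whose vertex set is $\cS$, regarded as a discrete set, and whose simplices are the finite sets of pairwise comparable members. A simplex $\sigma$ is ordered by position in $X$. Let $R_\sigma$ be the region between its first and last vertex; for a vertex, this is the surface itself. Then $\sigma\mapsto\cS(R_\sigma)$ is a monotone assignment of contractible sets. So it carries a map $|\cK|\to\cS$.

Every map $u:S^k\to\cS$ factors through $|\cK|$ up to homotopy. Indeed, choose equivariant bicollars of the surfaces $u(s)$ that depend continuously on $s$. Choose widths $r_0<\dots<r_k$, and triangulate $S^k$ finely. For a simplex $\sigma$, let $R^\sigma$ be the bicollar of width $r_{\dim\sigma}$ of the surface at the barycenter. Then $u(\sigma)\subset\cS(R^\sigma)$, and $R^\tau$ lies in the interior of $R^\sigma$ for each proper face $\tau$. Sending the barycenter of $\sigma$ to the bottom of $R^\sigma$ defines a simplicial map from the barycentric subdivision to $\cK$. Its composition with $|\cK|\to\cS$ is homotopic to $u$, because both maps are carried by $\sigma\mapsto\cS(R^\sigma)$.

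It remains to contract an arbitrary finite subcomplex $L$ in $\cK$.

\medskip
\emph{Step 2: Surgery.} For a vertex $v$ of $L$, write $F_v$ for the surface in $X$ and $S_v$ for the image of $\Ga F_v$ in $M$. Let $F_*$ be a generic parallel copy of $F$. The corresponding surface $S_*\subset M$ is transverse to every $S_v$, and its boundary is disjoint from theirs.

An {\bf exchange region} for $v$ is a region $R$ in the interior of $M$ across which a connected subsurface $P'\subset S_v$ is parallel to a subsurface $P\subset S_*$, with $\D P=\D P'\neq\emptyset$.

\begin{claim}
If some $S_v$ meets $S_*$, then some vertex $v$ has an exchange region $R$ such that $R\cap S_v=P'$, distinct $G$-translates of $R$ are disjoint, and $R\cap S_w=\emptyset$ for all $w$ adjacent to $v$.
\end{claim}

\begin{proof}
Suppose first that some intersection circle is null-homotopic. Among all such circles, for all $v$, choose one whose disk $P\subset S_*$ is innermost. It also bounds a disk $P'\subset S_v$, and $P\cup P'$ bounds a ball $R$. Neither $S_v\setminus P'$ nor an adjacent $S_w$ meets $\D R$. No component of these surfaces lies in $R$, since each one meets $\D M$ or carries a nontrivial loop. An element of finite order cannot map a disk or a ball properly into itself. So the translates of $P$, of $P'$ and of $R$ are equal or disjoint.

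Now suppose that all intersection circles are essential, and that $S_v$ meets $S_*$. Write $F_v=f(F_t)$ with $F_t\neq F_*$. In the tree dual to $\Ga F_*$, the group $A$ fixes the vertex containing $F_t$, and $F_v$ stays within bounded distance of this vertex. Take a component of $F_v\setminus\Ga F_*$ at maximal distance. It misses $\D X$, and its whole frontier lies on one translate of $F_*$. Its image in $M$ is therefore homotopic rel boundary into $S_*$, and (C) gives an exchange region.

Choose an exchange region $R$ that is minimal under inclusion, among all vertices, and let $v$ be its vertex. Suppose that $S_v$ or an adjacent $S_w$ met the interior of $R$. Since $R$ is a handlebody, this would give an incompressible surface in $R$ with nonempty boundary in $P$. By (C) it would cut off a smaller exchange region. The same argument, with $P'$ in place of $P$, applies to $S_*$. So $R$ is the closure of a component of $M\setminus(S_v\cup S_*)$, and it misses each adjacent $S_w$. The coorientations are $G$-invariant, so all translates of $R$ lie on the same side of $S_v$, and on the same side of $S_*$. Hence two of them that share a face or a corner circle are equal.
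\end{proof}

In $S_v$, replace the translates of $P'$ by those of $P$. Then push the result slightly off $S_v$ and across $P$, equivariantly, toward the side of $S_v$ on which $R$ lies. The new surface is parallel to $S_v$ across a region that misses every adjacent $S_w$. By (D3) this region is an equivariant product. So we get a vertex $v'$ of $\cK$ that is comparable with $v$ and with all neighbors of $v$ in $L$. Replacing $v$ by $v'$ changes the inclusion of $L$ by a homotopy and lowers the total number of intersection circles. By induction, we may assume that every $S_v$ is disjoint from $S_*$.

\medskip
\emph{Step 3: The disjoint case.} If every $F_v$ is comparable with $F_*$, then $L$ lies in a cone and we are done. Otherwise, for some $v$, another translate of $F_*$ or $F_v$ lies between $F_*$ and $F_v$. This forces $\D S=\emptyset$. By symmetry, assume that it is a translate of $F_*$, and that $F_v=f(F_*)$ lies on the positive side of $F_*$. Let $\ga F_*$ be the nearest such translate. By (C) and (D3), the component $X_+$ of $X\setminus\Ga F_*$ on the positive side of $F_*$ is an $A$-equivariant product, bounded by $F_*$ and $\ga F_*$.

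If $\ga F_*$ were cooriented into $X_+$, then $\ga$ would preserve $X_+$ and exchange its two ends. So $\ga F_v$ would lie on the negative side of $F_*$, and hence of $F_v$. But $\ga F_v=f(\ga F_*)$ lies on the positive side of $f(F_*)=F_v$.

Thus $X$ is the union of the slabs $\ga^nX_+$, $n\in\Z$, and each $\ga^nF_*$ belongs to $\cS$. Let $\cK_n$ be the full subcomplex spanned by $\ga^nF_*$ and the members of $\cS$ lying in the two open slabs adjacent to it. Each slab contains exactly one translate of such a member, so $\cK_n$ is a cone with apex $\ga^nF_*$. The cones $\cK_n$ cover $L$, and non-consecutive ones are disjoint. The intersection $\cK_n\cap\cK_{n+1}$ is contractible, because each of its finite subcomplexes is coned off by a surface close to $\ga^nF_*$. Hence $\bigcup_n\cK_n$ is contractible.
\end{proof}

\begin{corollary}\label{cor_seifert}
The group $\cD(X,\Ga)$ is contractible if $M$ is a handlebody, or if $\D M\ne\emptyset$ and $M$ has a $G$-invariant Seifert fibration.
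\end{corollary}

\begin{proof}
By (D5), a handlebody is cut into balls by an invariant family of disks. Replacing each disk by two parallel copies gives an invariant coorientation. Now apply Proposition~\ref{prop_split}, (D1) and Proposition~\ref{prop_concordance}.

In the Seifert case, the universal cover of the base is cut into compact disks by an invariant family of disjoint arcs, which we double in the same way. The vertical annuli over these arcs cut $M$ into solid tori.
\end{proof}

\section{Closed hyperbolic orbifolds}\label{sec_hyperbolic}

The following theorem is all that we need from Ricci flow.

\begin{theorem}[{\cite[\S\S3, 6]{BK1}}]\label{thm_BK}
Let $(M,g_M)$ be a closed orientable hyperbolic $3$-manifold. To every Riemannian metric $g$ on $M$ one can assign an open set $U_g\subset M$ and a metric $\check g$ on $U_g$, such that:
\begin{enumerate}[label=(\arabic*)]
\item $(U_g,\check g)$ is isometric to the complement of a finite set in $(M,g_M)$, whose cardinality is bounded on compact families of metrics.
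\item If $g$ is hyperbolic, then $(U_g,\check g)=(M,g)$.
\item If $g_j\to g$, then each compact $K\subset U_g$ lies in $U_{g_j}$ for large $j$, and $\check g_j\to\check g$ smoothly on $K$.
\item The assignment commutes with diffeomorphisms of $M$.
\end{enumerate}
\end{theorem}

Property (4) holds because $(U_g,\check g)$ is constructed canonically from the singular Ricci flow starting at $g$, which is unique.

\begin{proposition}\label{prop_hyperbolic}
If $\Ga\subset\isom(\HH^3)$ is discrete and cocompact, then $\Diff^\Ga(\HH^3)$ is contractible. Consequently $\isom(\HH^3/\Ga)\hookrightarrow\Diff(\HH^3/\Ga)$ is an equivalence.
\end{proposition}

\begin{proof}
The second statement follows from the first and Mostow rigidity.

Let $g$ be a $G$-invariant metric on $M=\HH^3/\Ga'$, and let $\iota_g:M\setminus\Sigma_g\to U_g$ be an isometry as in (1). Let $B$ be a union of disjoint round balls containing $\Sigma_g$ in its interior. Each sphere in $\iota_g(\D B)$ bounds a ball in $M$. This ball cannot contain $\iota_g(M\setminus B)$, since $M$ is not a connected summand of $S^3$. So the complement of $\iota_g(M\setminus B)$ is a union of balls, and $\iota_g$ is an isomorphism on $\pi_1$.

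By Mostow rigidity, we may normalize $\iota_g$ so that it has a $\Ga'$-equivariant lift. The centralizer of $\Ga'$ in $\isom(\HH^3)$ is trivial, so this determines $\Sigma_g$, $\iota_g$ and the lift uniquely. By uniqueness and (4), the lift is $\Ga$-equivariant.

If $g_j\to g$, then by (3) the maps $\iota_{g_j}^{-1}\iota_g$ subconverge on $M\setminus\Sigma_g$ to isometries. By the normalization, each limit is the identity. Thus $\Sigma_g$ is upper semicontinuous in $g$, and $\iota_g$ is continuous in $g$ away from $\Sigma_g$.

Now let $f:S^k\to\Diff^\Ga(\HH^3)$ be continuous. Extend the metrics $(f_p)_*g_M$ to a family of $G$-invariant metrics parametrized by $p\in D^{k+1}$. We obtain sets $\Sigma_p$, with at most $n$ points each, and embeddings $\iota_p$. For $p\in S^k$ we have $\Sigma_p=\emptyset$ and $\iota_p=f_p$.

Fix a small $\eps>0$. Triangulate $D^{k+1}$ so finely that for each simplex $\sigma$ there is a point $p_\sigma$ such that $\Sigma_p$ lies in the $\eps$-neighborhood of $\Sigma_{p_\sigma}$ for all $p\in\sigma$. By induction on $\dim\sigma$, we choose a $G$-invariant union $B_\sigma$ of disjoint round balls. Its interior is to contain this neighborhood, and also $B_\tau$ for every proper face $\tau$.

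For the induction step, suppose that we must cover a $G$-invariant family of $\nu$ balls of radius at most $r$. For some $r'=10^jr$ with $1\leq j\leq\nu^2$, no two centers have distance in $(r',10r']$. Then having distance at most $r'$ is an equivalence relation on the centers. The balls of radius $3r'$ about the circumcenters of the classes are disjoint, $G$-invariant, and cover the given balls. The number of balls and the ratio of their radii to $\eps$ stay bounded in terms of $n$ and $k$. So for small $\eps$ all the balls are embedded.

Let $E_\sigma$ be the space of pairs $(p,h)\in\sigma\times\Diff^\Ga(\HH^3)$ such that $h$ agrees with the lift of $\iota_p$ outside the preimage of $B_\sigma$. By isotopy extension, $E_\sigma\to\sigma$ is a fiber bundle. Its fibers are nonempty, since by (D1) and (A) the map $\iota_p$ extends equivariantly over the balls. Each fiber is a product of groups $\Diff^H(D^3\rel\D)$, so it is contractible by Proposition~\ref{prop_concordance}. Since $E_\tau\subset E_\sigma$ for faces $\tau\subset\sigma$, we can extend $f$ over $D^{k+1}$ by induction on the skeleta.
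\end{proof}

\section{Proof of Theorem~\ref{thm_main}}\label{sec_main}

\subsection{The complement of the singular graph}\label{subsec_graph}
In this subsection and in Lemma~\ref{lem_finite}, $\cO=X/\Ga$ with $X=\R^3$ or $S^3$. Let $\cO^+=X/\Ga^+$ be the orientation cover, with deck involution $\tau$. If $\cO$ is orientable, then $\cO^+=\cO$ and we omit $\tau$.

The singular set of $\cO^+$ is a disjoint union of circles and trivalent graphs. Drill first its vertices and then its edges, $\tau$-invariantly. This gives a manifold $N^+$ and an orbifold $N=N^+/\tau$. The boundary of $N^+$ consists of tubes around the edges, together with a union $\Phi$ of pairs of pants, one for each vertex.

Let $W$ be the double of $N^+$ along $\Phi$, with reflection $\rho$. If $\Phi=\emptyset$, put $W=N^+$ and omit $\rho$. Then $\D W$ is a union of tori, and $J:=\langle\tau,\rho\rangle$ acts on $W$. The orbifold $W/J$ is $N$ with the image of $\Phi$ turned into a mirror.

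\begin{lemma}\label{lem_W}
The manifold $W$ is irreducible. Suppose that it is not a solid torus and is not modeled on $\sol$, and let $\mathcal T$ be its $J$-invariant family of JSJ tori. Then:
\begin{enumerate}[label=(\arabic*)]
\item $\mathcal T$ is disjoint from $\Phi$.
\item The components of $\mathcal T$ in $N^+$ are $\pi_1$-injective in $\cO^+$.
\item If a Seifert piece meets $\Phi$, then $N^+$ is the product of a pair of pants and an interval, and $\cO^+$ is the suspension of a spherical $2$-orbifold.
\end{enumerate}
\end{lemma}

\begin{proof}
By (D1), every sphere with at most two cone points in $\cO^+$ bounds a ball whose singular set is empty or an unknotted arc. In particular, no sphere has exactly one cone point. Hence $N^+$ is irreducible and $\Phi$ is incompressible, so $W$ is irreducible.

(1) A torus $T\subset\mathcal T$ that meets $\Phi$ is $\rho$-invariant. So it is the double of an annulus in $N^+$ whose boundary circles are parallel to cuffs of $\Phi$. Cap off the annulus by two disks with one cone point each. The resulting sphere bounds a ball containing no vertex. So the annulus is parallel into $\Phi$, or to a tube together with two collars in $\Phi$. Then $T$ bounds a solid torus or is parallel to $\D W$, a contradiction.

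(2) If $T$ is not $\pi_1$-injective, then by (D5) it has a compressing disk in $\cO^+$, necessarily with exactly one cone point. Compression gives a sphere with two cone points, which bounds a ball. So either $T$ bounds a solid torus with singular core, or $T$ lies in the complement of an unknotted arc in a ball. In the first case $T$ is parallel to $\D W$, and in the second it is compressible in $W$. Both are impossible.

(3) An incompressible pair of pants in a Seifert manifold is horizontal, so it meets every boundary torus. By (1), the piece is all of $W$. Thus $N^+$ is an $I$-bundle with horizontal boundary $\Phi$. It is a product, because a pair of pants has odd Euler characteristic.
\end{proof}

If $\tau$ exchanges the sides of a torus in $\mathcal T\cap N^+$, we replace that torus by two parallel copies. The resulting family has a $\tau$-invariant coorientation, and it cuts $\cO$ into {\bf pieces}. For a piece $Q$, define $Q^+$, $N_Q$, $W_Q$ and $J$ as above. By Lemma~\ref{lem_W} and geometrization, $W_Q$ is hyperbolic or Seifert fibered.

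\subsection{Hyperbolic pieces}
Suppose that $W_Q$ is hyperbolic. An involution of a torus preserves a slope, so we may choose a $\tau$-invariant system $\mu$ of slopes on $\D Q^+$. Let $\Diff(Q,\mu)$ be the group of diffeomorphisms that preserve $\mu$.

\begin{lemma}\label{lem_finite}
There is a finite subgroup $K\subset\Diff(Q,\mu)$ whose inclusion is an equivalence.
\end{lemma}

\begin{proof}
The slopes $\mu$ and the meridians of the tubes give a $J$-invariant system of slopes on $\D W_Q$. Fill along these slopes with solid tori whose cores have a large cone order $m>2$. The resulting closed orbifold is hyperbolic by Thurston's Dehn filling theorem \cite{Th}, and the action of $J$ extends to it. The quotient $\cO'$ is also the quotient of a closed hyperbolic manifold by a finite group, so it is hyperbolic by (D1). By Proposition~\ref{prop_hyperbolic}, $\Diff(\cO')$ is equivalent to the finite group $\isom(\cO')$.

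Every diffeomorphism of $\cO'$ preserves the cores, because all other rotations have order $2$. Drill the cores and then the mirror $\Phi$, using metric neighborhoods. This recovers $N_Q$. By Lemma~\ref{lem_drill}, the group of diffeomorphisms of $N_Q$ that preserve $\Phi$ and all the slopes is equivalent to a finite subgroup. The same is then true of the subgroup that also preserves $\D Q$ and the original cone orders, since this is a union of components. Now apply Lemma~\ref{lem_drill} again, to the edges and vertices of $Q$.
\end{proof}

From now on $X=\R^3$. Then $W$ is not a solid torus, since $\Ga^+$ is not cyclic. By Lemma~\ref{lem_W}(2), each piece is the quotient of an aspherical action $(X_Q,\Ga_Q)$, whose boundary components are planes.

\begin{lemma}\label{lem_hyp_piece}
If $W_Q$ is hyperbolic, then $\cD(X_Q,\Ga_Q)$ is contractible.
\end{lemma}

\begin{proof}
An equivariant diffeomorphism that preserves each boundary plane preserves $\mu$. So $\cD(X_Q,\Ga_Q)$ is equivalent to the discrete group $\td K$ of those lifts of elements of $K$ that commute with $\Ga_Q$ and preserve each boundary plane. We show that $\td K$ is trivial, following the argument of Borel and Conner--Raymond \cite{CR}.

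Suppose that $h\in\td K$ has prime order $p$. If $Q$ is closed, then the fixed set of $h$ is a $\Ga_Q$-invariant submanifold, which is $\Z/p$-acyclic by Smith theory. Since $H_3(\Ga_Q';\Z/p)\neq0$, it has dimension $3$, so $h$ is trivial. If $\D Q\neq\emptyset$, the same argument shows that $h$ fixes a boundary plane pointwise, so again $h$ is trivial.

Suppose that $h\in\td K$ has infinite order. Then some power $z$ of $h$ lies in $\Ga_Q'$ and is central in $\Ga_Q$. By the Seifert fiber space theorem \cite{CJ,Ga1}, after shrinking $\Ga_Q'$ we may assume that $X_Q/\Ga'_Q$ is a circle bundle whose fiber subgroup is commensurable with $\langle z\rangle$ and central in $\Ga_Q$. By (D2), there is an invariant Seifert fibration, and $\Ga_Q$ preserves the orientation of its fibers. Hence every rotation axis is a fiber. So $W_Q$ is Seifert fibered, a contradiction.
\end{proof}

\subsection{Seifert pieces}

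\begin{lemma}\label{lem_seif_piece}
If $W_Q$ is Seifert fibered and $\D W_Q\ne\emptyset$, then $\cD(X_Q,\Ga_Q)$ is contractible.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem_W}(3), the piece $Q$ has no vertices. The involution $\tau$ preserves some fiber subgroup. Indeed, the fibration is unique up to isotopy except in two cases. The twisted $I$-bundle over the Klein bottle has two non-isomorphic fibrations, and for $T^2\times I$ an involution of $\Z^2$ has a rational eigenline. By (D2), we may take the fibration of $W_Q$ to be $\tau$-invariant.

No meridian is a fiber. Otherwise a rotation would generate a normal subgroup of $\Ga_Q^+$, its axis would be invariant, and $\Ga_Q$ would be virtually cyclic. So the fibration extends over the tubes. If $\D Q\neq\emptyset$, we conclude by Corollary~\ref{cor_seifert}.

Now let $Q=\cO$ be closed. Then $\Ga$ preserves a fibration $X\to B$ by lines over a plane, and it acts on $B$ through a quotient group $\Lambda$. The rotation axes are fibers, and there is at least one. Drilling them gives a fibration $\wh X\to\wh B$, and $\Diff^\Ga(X)\simeq\Diff^\Ga(\wh X)$ by Lemma~\ref{lem_drill}.

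Let $\td X\to\td B$ be the induced fibration of universal covers, and let $\Pi$ be the group of all lifts of $\Ga$ to $\td X$. Distinct boundary planes of $\td X$ have distinct stabilizers, so $\Diff^\Pi(\td X)$ is contractible by Corollary~\ref{cor_seifert}. The map $\Diff^\Pi(\td X)\to\Diff^\Ga(\wh X)$ is a local homeomorphism. It is injective, since $\pi_1(\wh X)=\pi_1(\wh B)$ is free of infinite rank and so has trivial center. It remains to show that it is onto, which we do in the manner of \cite{BH}.

A lift of $f\in\Diff^\Ga(\wh X)$ induces an automorphism $\varphi$ of $\Pi$ that descends to the identity of $\Ga$. The kernel $C$ of the action of $\Pi$ on $\td B$ is the largest virtually cyclic normal subgroup. So $\varphi$ induces an automorphism $\bar\varphi$ of $\Pi/C$, which permutes the boundary stabilizers. Apply Macbeath's theorem (A) to the group generated by $\Pi/C$ and the reflections in $\D\td B$. It shows that $\bar\varphi$ is induced by a diffeomorphism of $\td B$. This descends to a $\Lambda$-equivariant diffeomorphism of $\wh B$, which we extend to $B$.

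By (A), the extension is equivariantly isotopic to the identity. The isotopy fixes the drilled points, because they are centers of rotations in $\Lambda$. Hence $\bar\varphi$ is conjugation by an element of $\pi_1(\wh B)$. After changing the lift of $f$, we have $\bar\varphi=\mathrm{id}$. Then, for each $x\in\Pi$, the element $\varphi(x)x^{-1}$ lies in $C$ and maps trivially to $\Ga$. Since $C$ injects into $\Ga$, we get $\varphi=\mathrm{id}$.
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
Unless $W$ is a closed Seifert manifold or is modeled on $\sol$, the theorem follows from Proposition~\ref{prop_split} and Lemmas~\ref{lem_hyp_piece} and~\ref{lem_seif_piece}. In the remaining cases $\Ga^+$ acts freely, and by (B) we may assume that $\Ga\neq\Ga^+$. Then $\cO^+$ has an orientation-reversing diffeomorphism, so its geometry is $\R^3$, $\HH^2\times\R$ or $\sol$. By (D1), we may assume that $\Ga$ acts by isometries.

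There is a nowhere vanishing closed $1$-form on $X$ that $\Ga$ preserves up to sign. This is clear for $\HH^2\times\R$ and $\sol$. In the flat case, the point group of $\Ga^+$ is cyclic or $(\Z/2)^2$, so the point group of $\Ga$ preserves a line.

As in \cite{Ti}, perturb the form, keeping its transformation law, so that its periods on $M$ are rational. A primitive is then an equivariant fibration $X\to\R$, where $\Ga$ acts on $\R$ through a discrete group of isometries. Cut $X$ along the orbit of a generic fiber. Each piece is a slab $F\times[-1,1]$, whose stabilizer $\Ga_1$ preserves the product structure given by the gradient lines of an invariant metric.

Since $\Ga^+$ acts freely, point stabilizers have order at most $2$. So the closed aspherical $2$-orbifold $(F\times\{0\})/\Ga_1$ has no corners, and its cone points have order $2$. It therefore contains an essential two-sided simple closed curve in its regular part. The vertical annuli over this curve cut the slab, modulo $\Ga_1\cap\Ga'$, into handlebodies. We conclude by Proposition~\ref{prop_split} and Corollary~\ref{cor_seifert}.

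The two formulations of the theorem agree, because $\Diff^\Ga(X)$ covers the kernel of $\Diff(\cO)\to\Out(\Ga)$, with deck group the center of $\Ga$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_geometric}]
Part (1) is Proposition~\ref{prop_hyperbolic}. In (2), every automorphism of $\Ga$ is induced by an affine map, by the theorems of Bieberbach and Auslander \cite{Au}. The affine maps commuting with $\Ga$ are the right translations by elements fixed by the holonomy group, and these form a contractible group. Now apply Theorem~\ref{thm_main}.

For (3) we argue as in \cite{BK3}. The linear part of an affine map that normalizes $\Ga$ normalizes the holonomy. So it preserves the plane orthogonal to the center, and it is conformal on that plane. It also preserves volume, so it is an isometry.
\end{proof}

\section{Proof of Theorem~\ref{thm_spherical}}\label{sec_spherical}

By de Rham's theorem (D1), the groups $\isom(\cO)$ and $\Diff(\cO)$ have the same image in $\Out(\Ga)$. So the theorem is equivalent to the statement that the centralizer $Z$ of $\Ga$ in $O(4)$ is equivalent to $\Diff^\Ga(S^3)$.

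Let $L\subset S^3$ be the union of the fixed circles of the nontrivial elements of $\Ga^+$. We use the notation of Subsection~\ref{subsec_graph}. Note that if a nontrivial rotation about a great circle $c$ preserves a great circle disjoint from $c$, then that circle is $c^\perp$.

\medskip
\emph{Case 1: $L=\emptyset$.} By (B), we may assume that $\Ga\ne\Ga^+$. The square of an orientation-reversing element fixes a circle, so it is trivial. Hence every such element is $\pm r$ for a reflection $r$. If two distinct reflections $r_1,r_2$ occurred in this way, then $\pm r_1r_2$ or its square would be a nontrivial rotation in $\Ga$. So $\Ga$ is $\langle r\rangle$, $\langle -r\rangle$ or $\langle r,-r\rangle$.

In the first and third cases, $\cO$ is $D^3/H$ with mirrored boundary, where $H\subset\{\pm1\}$. By Lemma~\ref{lem_drill} and Proposition~\ref{prop_concordance}, we get $\Diff(\cO)\simeq\Diff(S^2/H)\simeq\isom(\cO)$. In the second case, drilling the two singular points gives $\RP^2\times I$. By Lemma~\ref{lem_rp2}, we get $\Diff(\cO)\simeq\Z/2\times SO(3)=\isom(\cO)$.

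\medskip
\emph{Case 2: $L$ consists of one or two circles.} Then $L$ is $c$ or $c\cup c^\perp$, the group $\Ga$ preserves the Clifford torus $T$ between these circles, and $Z\subset O(2)\times O(2)$. Drilling $L$ gives a solid torus or $T\times I$. By Lemma~\ref{lem_drill}, $\Diff^\Ga(S^3)$ is equivalent to the group $\cG$ of equivariant diffeomorphisms of this manifold that preserve each boundary component and the two meridian slopes of $T$.

Consider first $T\times I$. Let $\Pi$ be the crystallographic group of all lifts of $\Ga$ to $\R^2\times I$, and let $\td Z\subset\td\cG$ be the groups of all lifts of $Z$ and $\cG$. The automorphism of $\Pi$ induced by an element of $\td\cG$ is also induced by an affine map of $\R^2$. This map preserves both slopes and commutes with $\Ga$ on $T$, so it lies in $\td Z$. The centralizer of $\Pi$ in $\td Z$ is a vector space. The centralizer in $\td\cG$ is contractible by Corollary~\ref{cor_seifert}, the invariant fibration being found as in Lemma~\ref{lem_seif_piece}. Hence $Z\simeq\cG$.

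For the solid torus, restriction to $T$ has contractible fiber by Corollary~\ref{cor_seifert}. Its image is equivalent to $Z$ by the same argument, using (A).

\medskip
In the remaining cases, $L$ contains at least three circles, so $W$ is not a solid torus. Since $\Ga$ is finite, Lemma~\ref{lem_W} shows that $W$ has no JSJ tori. So $W$ is hyperbolic or Seifert fibered.

\medskip
\emph{Case 3: $W$ is hyperbolic.} By Lemma~\ref{lem_finite}, $\Diff(\cO)$ is equivalent to a finite subgroup $K$. By (D1), the group $K$ preserves a spherical metric on $\cO$. After conjugating by a diffeomorphism, we may assume that this is the given metric, so $K\subset\isom(\cO)$.

An isometry that is isotopic to the identity induces a diffeomorphism of $W$ that is homotopic to the identity and lies in a compact group. Since $W$ is aspherical and $\pi_1(W)$ has trivial center, this diffeomorphism is trivial \cite{CR}. So $\isom(\cO)$ injects into $\pi_0\Diff(\cO)=K$, and hence $K=\isom(\cO)$.

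\medskip
\emph{Case 4: $W$ is Seifert fibered and $\Phi\neq\emptyset$.} By Lemma~\ref{lem_W}(3), we have $N^+=P\times I$ and $W=P\times S^1$, where $P$ is a pair of pants. The group $\Pi:=\pi_1(W/J)$ has trivial center, since $\rho$ reverses the fiber. By Lemma~\ref{lem_drill}, (D2) and Corollary~\ref{cor_seifert}, the components of $\Diff(\cO)$ are contractible, and they are distinguished by their images in $\Out(\Pi)$.

A diffeomorphism of $\cO^+$ determines a permutation of the two vertices and a mapping class of $P$ that respects the cone orders. Each such pair is realized by exactly one isometry of the suspension $\cO^+$. Thus $\isom(\cO)$ injects into $\pi_0\Diff(\cO)$.

Given $f\in\Diff(\cO)$, lift it to $f^+\in\Diff(\cO^+)$, and let $u$ be the corresponding isometry. By uniqueness, $u$ commutes with $\tau$. The map $u^{-1}f^+$ fixes both vertices, and it has a lift that commutes with $\pi_1(N^+)$. As this group has trivial center, the lift commutes with $\pi_1(N)$. So its extension by reflection commutes with $\Pi$. Hence $f$ is isotopic to an isometry.

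\medskip
\emph{Case 5: $W$ is Seifert fibered and $\Phi=\emptyset$.} If a meridian were a fiber, then $\Ga^+$ would preserve the corresponding axis $c$, and we would have $L\subset c\cup c^\perp$. So the fibration extends to $\cO^+$. Its Euler number is nonzero, because $\Ga$ is finite. The fibration of $N^+$ is unique up to isotopy, since $L$ has at least three components. Therefore $\cO^+$ has no orientation-reversing diffeomorphism, and $\cO=\cO^+$.

By \cite{MeSe}, the map $\pi_0\isom(\cO)\to\pi_0\Diff(\cO)$ is bijective. By Lemma~\ref{lem_drill} and Corollary~\ref{cor_seifert}, $\Diff_0(\cO)$ is aspherical, and its fundamental group is the center of $\pi_1(N)$. This center is trivial or generated by the fiber. The group $\isom_0(\cO)$ acts effectively on $N$. So it is trivial, or it is a circle whose generic orbit generates the center.

It remains to show that $\isom_0(\cO)$ is nontrivial if the center is nontrivial. In that case the fibers are the orbits of a circle action on $\cO$, which lifts to a circle action on $S^3$ commuting with $\Ga$. For each $m$, apply (D1) to the finite group generated by $\Ga$ and $\Z/m\subset S^1$. It shows that $Z$ contains an element of order $m$. So $Z$ has positive dimension. \qed

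\section{Proof of Theorem~\ref{thm_prime}}

We begin by extending Lemma~\ref{lem_surfaces}. Let $Y$ be a compact irreducible $3$-manifold and $S$ a two-sided projective plane in its interior. Alternatively, let $Y$ be the twisted $S^2$-bundle over $S^1$ and $S$ a fiber. Let $X$ be the universal cover of $Y$, with deck group $\Ga$, and define $\cS$ as in Section~\ref{sec_splitting}.

\begin{lemma}\label{lem_spheres}
In these cases too, $\cS$ is contractible.
\end{lemma}

\begin{proof}
We follow the proof of Lemma~\ref{lem_surfaces}, with $M=Y$ and $G$ trivial. Two points change.

First, members of $\cS$ are now spheres, and each side of one is unbounded or meets $\D X$. So disjoint members are again cooriented in the same direction. The region between them is compact and simply connected, and hence is $S^2\times I$. Their stabilizer has order at most $2$, and it acts on this region in the standard way by \cite{Li}. This replaces (C) and (D3).

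Second, every intersection circle in Step 2 is two-sided in both surfaces, so it bounds a disk in each. Only the first case of the Claim occurs. In the twisted bundle there are two choices for $P'$. We take the one for which the sphere $P\cup P'$ separates, and hence bounds a ball.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_prime}(1)]
Write $Y=(F\times\R)/\langle t\rangle$, where $t(x,s)=(ax,s+1)$ and $(F,a)$ is $(\RP^2,\mathrm{id})$ or $(S^2,-\mathrm{id})$. Let $\cG$ be the centralizer of $t$ in $\Diff(F\times\R)$. Then $\cG/\langle t\rangle$ has index $2$ in $\Diff(Y)$.

By Lemma~\ref{lem_spheres}, $\cG$ is equivalent to the stabilizer of $F\times\{0\}$. By Proposition~\ref{prop_concordance} and (A), and because $a$ is central, this stabilizer is equivalent to the free loop group $\mathcal L\isom(F)$. So the inclusion $\R\times\mathcal L\isom(F)\subset\cG$ is an equivalence. In both cases the quotient by $t=(1,a)$ is $S^1\times\mathcal LSO(3)$, which is homeomorphic to $S^1\times SO(3)\times\Omega SO(3)$. (The analogous computation for $S^2\times S^1$ is due to Hatcher \cite{Ha2}.)
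\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_prime}(2)]
Here $Y$ is irreducible, and $k\geq1$ by the projective plane theorem. The family $P=P_1\cup\dots\cup P_k$ is unique up to isotopy \cite{Ne}.

Since $Y\neq\RP^2\times S^1$ and the $P_i$ are pairwise non-parallel, no two components of the preimage of $P$ in $X$ cobound a product. So no isotopy permutes the planes nontrivially or reverses a coorientation, and the space $\cS$ of Lemma~\ref{lem_spheres} is simply the isotopy class of the plane. Apply the lemma to $P_1$, then to $P_2$ in the manifold cut along $P_1$, and so on. We find that the space of all maximal families is contractible. Hence $\Diff(Y)\simeq\Diff(Y,P)$.

Let $N$ be $Y$ cut along $P$, and let $\cO$ be the orbifold obtained by coning off $\D N$. Each component of $\cO$ has the form $M/\tau$, where $M$ is a closed orientable manifold and $\tau$ is an involution with isolated fixed points.

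We claim that $M$ is aspherical. If $\pi_2(M)\neq0$, then (D5) gives an essential sphere that is $\tau$-invariant or disjoint from its translate. If it contains a fixed point, then $\tau$ exchanges its sides, and we push it off itself. It then projects to a sphere or a two-sided projective plane in $N$. The former bounds a ball and the latter is parallel to $\D N$, contradicting that the sphere is essential. If $\pi_1(M)$ were finite, then by (D1) and Case 1 of Section~\ref{sec_spherical}, the corresponding component of $N$ would be $\RP^2\times I$. This is excluded, which proves the claim.

So Theorem~\ref{thm_main} applies to each component $\R^3/\Ga_j$ of $\cO$. A central element of $\Ga_j$ commutes with infinitely many point reflections. It fixes all their centers, so it is trivial. By Theorem~\ref{thm_main} and Lemma~\ref{lem_drill}, the group $\Diff(N)\simeq\Diff(\cO)$ has contractible components.

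Let $\cG\subset\Diff(N)$ be the subgroup that preserves the pairing of the boundary components. Thus $\cG\simeq H$. Comparing the restrictions to the two copies of each $P_i$ defines a fibration
\[ \cG\longrightarrow\Diff(\RP^2)^k\simeq SO(3)^k , \]
whose fiber is equivalent to $\Diff(Y,P)$. The base is connected, and the total space is homotopy discrete. Hence the fiber is equivalent to $H\times(\Omega SO(3))^k$.
\end{proof}

\begin{thebibliography}{HKMR}
\small

\bibitem[Au]{Au} L. Auslander, \emph{Bieberbach's theorems on space groups and discrete uniform subgroups of Lie groups}, Ann. of Math. 71 (1960).

\bibitem[BK1]{BK1} R. Bamler and B. Kleiner, \emph{Ricci flow and diffeomorphism groups of 3-manifolds}, J. Amer. Math. Soc. 36 (2023), arXiv:1712.06197.

\bibitem[BK2]{BK2} R. Bamler and B. Kleiner, \emph{Ricci flow and contractibility of spaces of metrics}, arXiv:1909.08710.

\bibitem[BK3]{BK3} R. Bamler and B. Kleiner, \emph{Diffeomorphism groups of prime 3-manifolds}, arXiv:2108.03302.

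\bibitem[BH]{BH} J. Birman and H. Hilden, \emph{On isotopies of homeomorphisms of Riemann surfaces}, Ann. of Math. 97 (1973).

\bibitem[BLP]{BLP} M. Boileau, B. Leeb and J. Porti, \emph{Geometrization of 3-dimensional orbifolds}, Ann. of Math. 162 (2005).

\bibitem[BBS]{BBS} R. Boyd, C. Bregman and J. Steinebrunner, \emph{Moduli spaces of 3-manifolds with boundary are finite}, arXiv:2404.12748.

\bibitem[CJ]{CJ} A. Casson and D. Jungreis, \emph{Convergence groups and Seifert fibered 3-manifolds}, Invent. Math. 118 (1994).

\bibitem[CR]{CR} P. Conner and F. Raymond, \emph{Manifolds with few periodic homeomorphisms}, Lecture Notes in Math. 299, Springer, 1972.

\bibitem[CZ]{CZ} S. Cuccagna and B. Zimmermann, \emph{On the mapping class group of spherical 3-orbifolds}, Proc. Amer. Math. Soc. 116 (1992).

\bibitem[dR]{dR} G. de Rham, \emph{Reidemeister's torsion invariant and rotations of $S^n$}, in Differential Analysis, Oxford Univ. Press, 1964.

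\bibitem[DL]{DL} J. Dinkelbach and B. Leeb, \emph{Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds}, Geom. Topol. 13 (2009).

\bibitem[EE]{EE} C. Earle and J. Eells, \emph{A fibre bundle description of Teichm\"uller theory}, J. Differential Geom. 3 (1969); C. Earle and A. Schatz, \emph{Teichm\"uller theory for surfaces with boundary}, J. Differential Geom. 4 (1970).

\bibitem[Ga1]{Ga1} D. Gabai, \emph{Convergence groups are Fuchsian groups}, Ann. of Math. 136 (1992).

\bibitem[Ga2]{Ga2} D. Gabai, \emph{The Smale conjecture for hyperbolic 3-manifolds}, J. Differential Geom. 58 (2001).

\bibitem[Ha1]{Ha1} A. Hatcher, \emph{Homeomorphisms of sufficiently large $P^2$-irreducible 3-manifolds}, Topology 15 (1976).

\bibitem[Ha2]{Ha2} A. Hatcher, \emph{On the diffeomorphism group of $S^1\times S^2$}, Proc. Amer. Math. Soc. 83 (1981).

\bibitem[Ha3]{Ha3} A. Hatcher, \emph{A proof of the Smale conjecture, $\Diff(S^3)\simeq O(4)$}, Ann. of Math. 117 (1983).

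\bibitem[He]{He} J. Hempel, \emph{3-Manifolds}, Ann. of Math. Studies 86, Princeton Univ. Press, 1976.

\bibitem[HKMR]{HKMR} S. Hong, J. Kalliongis, D. McCullough and J. H. Rubinstein, \emph{Diffeomorphisms of elliptic 3-manifolds}, Lecture Notes in Math. 2055, Springer, 2012.

\bibitem[Iv]{Iv} N. Ivanov, \emph{Groups of diffeomorphisms of Waldhausen manifolds}, Zap. Nauchn. Sem. LOMI 66 (1976).

\bibitem[KM]{KM} J. Kalliongis and D. McCullough, \emph{Homeotopy groups of irreducible 3-manifolds which may contain two-sided projective planes}, Pacific J. Math. 153 (1992).

\bibitem[Li]{Li} G. R. Livesay, \emph{Involutions with two fixed points on the three-sphere}, Ann. of Math. 78 (1963).

\bibitem[Lu]{Lu} T. Lucas, \emph{Birman--Hilden theory for 3-manifolds}, arXiv:2408.07798.

\bibitem[Mac]{Mac} A. M. Macbeath, \emph{The classification of non-euclidean plane crystallographic groups}, Canad. J. Math. 19 (1967).

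\bibitem[McS]{McS} D. McCullough and T. Soma, \emph{The Smale conjecture for Seifert fibered spaces with hyperbolic base orbifold}, J. Differential Geom. 93 (2013).

\bibitem[MeSe]{MeSe} M. Mecchia and A. Seppi, \emph{Isometry groups and mapping class groups of spherical 3-orbifolds}, Math. Z. 292 (2019), arXiv:1607.06281.

\bibitem[MS]{MS} W. Meeks and P. Scott, \emph{Finite group actions on 3-manifolds}, Invent. Math. 86 (1986).

\bibitem[MY]{MY} W. Meeks and S.-T. Yau, \emph{Topology of three dimensional manifolds and the embedding problems in minimal surface theory}, Ann. of Math. 112 (1980); \emph{The equivariant Dehn's lemma and loop theorem}, Comment. Math. Helv. 56 (1981).

\bibitem[Ne]{Ne} S. Negami, \emph{Irreducible 3-manifolds with non-trivial $\pi_2$}, Yokohama Math. J. 29 (1981).

\bibitem[Th]{Th} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

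\bibitem[Ti]{Ti} D. Tischler, \emph{On fibering certain foliated manifolds over $S^1$}, Topology 9 (1970).

\bibitem[Wa]{Wa} F. Waldhausen, \emph{On irreducible 3-manifolds which are sufficiently large}, Ann. of Math. 87 (1968).

\end{thebibliography}

\end{document}
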